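\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Rem}[Thm]{Remark}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\cN{\mathcal{N}}
\def\cB{\mathcal{B}}

\begin{document}

\title[Discreteness of the Schr\"odinger--Newton spectrum]
{Discreteness of the Schr\"odinger--Newton spectrum and soliton resolution
for damped Hartree waves without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study all complex-valued normalized solutions of the Schr\"odinger--Newton
system in $\R^3$, with no assumption on sign, symmetry or nondegeneracy. We prove
that their eigenvalues form a sequence $\mu_1<\mu_2<\cdots\to0$, and that the
solutions belonging to each eigenvalue are compact up to translations.

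First, by a local Pohozaev identity on half-spaces, we show that a solution of
frequency one and large mass $M$ is exponentially localized in one ball of radius
$CM\log M$. This order is sharp. Then we deduce that the critical levels do not
accumulate. Both results extend to general Riesz kernels, of either sign, and allow
a local cubic term. Finally, we prove a one-sided \L ojasiewicz inequality which
survives the failure of the Palais--Smale condition. It implies that every global
solution of the damped Klein--Gordon equation with attractive Hartree
nonlinearity converges to a single stationary state.
\end{abstract}

\maketitle

\section{Introduction and our main results}

We consider the Schr\"odinger--Newton system
\begin{equation}\label{SN}
\begin{cases}
-\Delta u=\psi u+\mu u,& x\in\R^3,\\
-\Delta\psi=4\pi|u|^2,& x\in\R^3,
\end{cases}
\qquad \int_{\R^3}|u|^2=1,
\end{equation}
where $u\in H^1(\R^3;\C)$ and $\psi=|x|^{-1}*|u|^2$. A real number $\mu$ is called
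an \emph{eigenvalue} if \eqref{SN} has a solution. The system describes Pekar's
polaron and Choquard's model of a plasma \cite{Lieb}. It also gives the stationary
states in Penrose's theory of gravitational state reduction \cite{MPT}.

The ground state is well understood. Lieb \cite{Lieb} proved its existence and
uniqueness, and its nondegeneracy was shown in \cite{Lenzmann,WW}. For positive
solutions of general Choquard equations we refer to \cite{MVS,Guide} and to the
recent papers \cite{FLZ,XZZ}. There are also many excited states. Infinitely many
radial ones were found by Lions \cite{Lions80}, see also \cite{TM}. Equivariant
solutions of related equations were obtained by Cingolani, Clapp and Secchi
\cite{CCS}, and odd solutions by Ghimenti and Van Schaftingen \cite{GVS}.
Computations in symmetry classes \cite{MPT,HMT} produce discrete lists of
eigenvalues.

This raises a basic question: \emph{is the set of all eigenvalues of \eqref{SN}
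discrete?} The closest result that we know is due to Shan, Shuai, Yang and Ye
\cite{SSYY}. They recently showed that the lowest level is isolated among
complex-valued solutions, and applied this to a magnetic problem. It is classical
that compactness and analyticity together make critical levels discrete
\cite{FNSS}; Ashida \cite{Ashida} used this for the Hartree--Fock functional below
its first threshold. For \eqref{SN} the obstacle is compactness. Sums of distant
translates of solutions form Palais--Smale sequences, so concentration-compactness
alone does not prevent a sequence of excited states from splitting.

Our first result answers the question.

\begin{Thm}\label{th1}
The eigenvalues of \eqref{SN} form a sequence
$$\mu_1<\mu_2<\cdots<0,\qquad \mu_n\to0.$$
For each $n$, the set of solutions with $\mu=\mu_n$ is compact in $H^1(\R^3;\C)$ up
to translations and has finitely many connected components. Moreover,
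$\mu_n\le-c\,(\log n/n)^2$ for some $c>0$.
\end{Thm}

After scaling, \eqref{SN} is the case $(N,\lambda,p,\kappa,g)=(3,1,2,1,0)$ of
\begin{equation}\label{eq}
-\Delta u+u=\cN(u):=\big(\kappa\Phi_u+g|u|^p\big)|u|^{p-2}u,\qquad
\Phi_u:=|x|^{-\lambda}*|u|^p,
\end{equation}
posed in $H:=H^1(\R^N;\C)$. We call it the Schr\"odinger--Newton case. Throughout
the paper we assume the following.

\medskip
\noindent\textbf{($H$).} \emph{$N\ge1$, $0<\lambda<N$, $p\ge2$,
$(N-2)p<2N-\lambda$, $\kappa\in\R\setminus\{0\}$ and $g\in\R$. If $g\ne0$, then
also $(N-2)p<N$.}
\medskip

This covers all subcritical Choquard equations with $p\ge2$, and the cubic
Schr\"odinger--Poisson equations in $\R^3$ with either sign of the Coulomb term.
The solutions of \eqref{eq} are the critical points of
$$S(u)=\frac12\|u\|^2-\frac1{2p}\int\big(\kappa\Phi_u+g|u|^p\big)|u|^p,
\qquad \|u\|^2=\int\big(|\nabla u|^2+|u|^2\big).$$

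The compactness in Theorem \ref{th1} comes from a bound on the size of a solution.

\begin{Thm}\label{th2}
Assume $(H)$. There is a constant $C$ with the following property. Let $u$ solve
\eqref{eq}, and put
$$M=(2+\|u\|^2)^{p-1},\qquad \varrho(M)=M\log M+M^{1/\lambda}.$$
Then there is a point $x_u\in\R^N$ such that
\begin{equation}\label{loc}
\int_{|x-x_u|>C\varrho(M)+r}\big(|\nabla u|^2+|u|^2\big)\le e^{-r/\sqrt N}
\qquad\text{for all }r\ge0.
\end{equation}
Consequently, every sequence of solutions on which $S$ is bounded has a subsequence
that converges in $H$ after translations.
\end{Thm}

\begin{Rem}\label{rem-sharp}
In the Schr\"odinger--Newton case the radius is $CM\log M$, and the logarithm cannot
be removed. See Proposition \ref{vortex}.
\end{Rem}

\begin{Thm}\label{th3}
Assume $(H)$ and $p=2$. For every $\Lambda>0$, the solutions of \eqref{eq} with
$S\le\Lambda$ form finitely many connected components, and $S$ takes only finitely
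many values on them.
\end{Thm}

Next we turn to the damped Klein--Gordon equation
\begin{equation}\label{KG}
u_{tt}+2\gamma u_t-\Delta u+u=\kappa\big(|x|^{-\lambda}*|u|^2\big)u+g|u|^2u,
\qquad\gamma>0.
\end{equation}
Soliton resolution asks whether each global solution approaches a sum of translates
of fixed stationary states. For local power nonlinearities, Feireisl \cite{Feireisl}
proved this along sequences of times. The full statement was proved for radial
solutions by Burq, Raugel and Schlag \cite{BRS}, and in dimension one by C\^ote,
Martel and Yuan \cite{CMY}. Without symmetry in higher dimensions the stationary
states are not classified and may be degenerate, and we know of no full resolution
theorem for a focusing equation of this type. We prove one for every $\kappa>0$.
There is at most one soliton, and it comes to rest.

\begin{Thm}\label{th4}
Assume $(H)$, $p=2$, $\kappa>0$ and $\lambda\le3$. Let $u$ be the solution of
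\eqref{KG} with arbitrary data in $H\times L^2$. Then either $u$ blows up in finite
time, or there are a solution $Q$ of \eqref{eq}, possibly zero, and constants
$C,\beta>0$ depending on $u$ such that
$$\|u(t)-Q\|+\|u_t(t)\|_{L^2}\le C(1+t)^{-\beta}\qquad\text{for all }t\ge0.$$
\end{Thm}

\begin{Rem}
For $N=3$, $g=1$ and $\kappa=0$ this is false, since there are solutions made of two
solitons that drift apart \cite{CMYZ}. Thus an arbitrarily weak Newtonian attraction
removes all multi-solitons of the damped cubic equation. We make no claim for
$\kappa=0$ or for $p<2$. Nor do we claim that each component in Theorem \ref{th3}
is a single orbit of the symmetry group.
\end{Rem}

Our starting point is an idea of Guo, Luo, Wang and Yang \cite{GLWY}, which builds
on \cite{LPW}. The local Pohozaev identity of the Schr\"odinger--Newton system
contains a volume integral, the force between different peaks, and this force is
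larger than all boundary terms. They used it to exclude solutions with several
ground state peaks at given distinct points of a trap. In our problem the profiles,
their number and their distances are unknown, so the force cannot be expanded. We
apply the identity on half-spaces instead. There the force has a sign pointwise, and
a crude lower bound shows that a solution has no gap of more than logarithmic width.
A counting argument then bounds its diameter.

For Theorem \ref{th4} we use the same comparison at the level of the energy. That
the nonlocal attraction beats the exponential overlap was exploited in \cite{GVS} to
obtain strict energy inequalities. We combine it with Simon's inequality
\cite{Simon} at each profile. The passage from a gradient inequality to convergence
follows Haraux and Jendoubi \cite{HJ}, and the bound on global solutions follows
Levine \cite{Levine} and Cazenave \cite{Cazenave}, as in \cite{CMY}.

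Section \ref{s2} contains estimates on slabs, and Theorem \ref{th2} is proved in
Section \ref{s3}. Theorems \ref{th1} and \ref{th3} are proved in Section \ref{s4}.
We establish the gradient inequality in Section \ref{s5} and Theorem \ref{th4} in
Section \ref{s6}. Known results and the Pohozaev identity are collected in
Appendices \ref{sa} and \ref{sb}.

We regard $H$ as a real Hilbert space. We write $|u|_s$ for the $L^s$ norm,
$\|\cdot\|_*$ for the norm of $H^{-1}$, and $\langle f,v\rangle$ for the pairing
that extends $\operatorname{Re}\int f\bar v$. As usual $2^*=2N/(N-2)$, with
$2^*=\infty$ if $N\le2$. Put $q_1=2Np/(2N-\lambda)$. Put $q_2=2p$ if $g\ne0$ and
$q_2=q_1$ otherwise. By $(H)$, $p<q_1\le q_2<2^*$. We set
$$[u]=|u|_{q_1}+|u|_{q_2},$$
and write $[u]_\Omega$ for the same norm on a set $\Omega$.

\section{Some estimates on slabs}\label{s2}

In this section and the next, $u\neq0$ solves \eqref{eq}, and all constants depend
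only on $N,\lambda,p,\kappa,g$. Let $A=2+\|u\|^2$, so that $M=A^{p-1}\ge A\ge2$. For
$n\in\Z$ let $\Sigma_n=\{n\le x_1<n+1\}$ and
$$a_n=\int_{\Sigma_n}\big(|\nabla u|^2+|u|^2\big),\qquad
b_n=\int_{\Sigma_n}\big(|\kappa|\Phi_u+|g||u|^p\big)|u|^p,\qquad
\nu_n=\int_{\Sigma_n}|u|^p,$$
$$w_n=A^{\frac p2-1}\big(\nu_n+[u]_{\Sigma_n}^p\big),\qquad
h_n=\sum_{m\in\Z}\frac{w_m}{(1+|n-m|)^{\lambda}}.$$

\begin{Lem}\label{slab}
There are $C_1>0$ and $\vartheta\in(0,1)$ such that
\begin{equation}\label{slab1}
\sum_mw_m\le C_1M,\qquad w_n\le C_1M\nu_n^\vartheta,\qquad b_n\le C_1h_na_n.
\end{equation}
In particular, $b_n\le CMa_n$.
\end{Lem}

\begin{proof}
The Sobolev inequality on a slab gives
\begin{equation}\label{sob}
\nu_n+[u]_{\Sigma_n}^p\le Ca_n^{p/2}\le CA^{\frac p2-1}a_n.
\end{equation}
Summing over $n$, we get the first estimate. Interpolation between $L^p(\Sigma_n)$
and $L^s(\Sigma_n)$, with a fixed $s\in(q_2,2^*)$, gives
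$\nu_n+[u]^p_{\Sigma_n}\le C\nu_n^\vartheta A^{p(1-\vartheta)/2}$. This implies the
second estimate.

For the third, let
$$I_{nm}=\int_{\Sigma_n}\int_{\Sigma_m}\frac{|u(x)|^p|u(y)|^p}{|x-y|^\lambda}\,dy\,dx.$$
If $|n-m|\le1$, then $I_{nm}\le C[u]_{\Sigma_n}^p[u]_{\Sigma_m}^p$ by \eqref{HLS}.
If $|n-m|\ge2$, then $|x-y|\ge(1+|n-m|)/3$ in the integral, so
$I_{nm}\le C\nu_n\nu_m(1+|n-m|)^{-\lambda}$. In both cases \eqref{sob} yields
$I_{nm}\le Ca_nw_m(1+|n-m|)^{-\lambda}$. Finally,
$|g|\int_{\Sigma_n}|u|^{2p}\le|g|[u]_{\Sigma_n}^{2p}\le Ca_nw_n$.
\end{proof}

Fix $\epsilon_0=1/(4eC_1)$ and define
$$\cB=\{n\in\Z:h_n\ge\epsilon_0\},\qquad d(t)=\operatorname{dist}(t,\cB).$$
The set $\cB$ is finite, because $h_n\to0$ as $|n|\to\infty$. It is not empty.
Indeed, testing \eqref{eq} with $u$ gives $\sum a_n\le\sum b_n$, whereas
$b_n\le a_n/(4e)$ for $n\notin\cB$. Away from $\cB$ we have an estimate of Agmon
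type.

\begin{Lem}\label{agmon}
We have
$$\int e^{d(x_1)}\big(|\nabla u|^2+|u|^2\big)\le CM^2.$$
\end{Lem}

\begin{proof}
Let $\varphi(x)=\min\{d(x_1),T\}$ and $J=\int e^\varphi(|\nabla u|^2+|u|^2)$. Test
\eqref{eq} with $e^\varphi u$. Since $|\nabla\varphi|\le1$, we obtain
$$\frac12J\le\sum_nb_n\sup_{\Sigma_n}e^\varphi.$$
If $n\in\cB$, then $\varphi\le1$ on $\Sigma_n$. These terms add up to at most
$CM\sum a_n\le CM^2$. If $n\notin\cB$, then
$$b_n\sup_{\Sigma_n}e^\varphi\le\frac{a_n}{4e}\cdot e\inf_{\Sigma_n}e^\varphi,$$
so the remaining terms add up to at most $J/4$. Hence $J\le CM^2$, and we let
$T\to\infty$.
\end{proof}

Let $R$ be the smallest positive integer with $C_1MR^{-\lambda}\le\epsilon_0/2$.
Then $R\le CM^{1/\lambda}$.

\begin{Lem}\label{heavy}
There is $K>0$ such that every $n\in\cB$ satisfies
\begin{equation}\label{near}
\sum_{|m-n|\le R}\frac{w_m}{(1+|n-m|)^\lambda}\ge\frac{\epsilon_0}2,
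\end{equation}
and $\nu_m\ge M^{-K}$ for some $m$ with $|m-n|\le R$.
\end{Lem}

\begin{proof}
By \eqref{slab1}, the terms with $|m-n|>R$ contribute at most $\epsilon_0/2$ to
$h_n$. This gives \eqref{near}. Hence $w_m\ge\epsilon_0/(4R+2)$ for some $m$ with
$|m-n|\le R$. By \eqref{slab1} again, $\nu_m^\vartheta\ge cM^{-1-1/\lambda}$. Since
$M\ge2$, the constant can be absorbed into a power of $M$.
\end{proof}

\section{The proof of Theorem \ref{th2}}\label{s3}

We first bound the force between the two sides of a slab.

\begin{Prop}\label{force}
For every $n\in\Z$,
\begin{equation}\label{force1}
\int_{x_1\ge n+1}\int_{y_1\le n}\frac{|u(x)|^p|u(y)|^p}{|x-y|^{\lambda+2}}\,dy\,dx
\le CM^3e^{-d(n)}.
\end{equation}
\end{Prop}

\begin{proof}
Fix a smooth nondecreasing function $\eta$ with $\eta=0$ on $(-\infty,0]$ and
$\eta=1$ on $[1,\infty)$. Apply \eqref{poho} with $X(x)=\eta(x_1-n)e_1$. Since $DX$
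is supported in $\overline{\Sigma_n}$, the left side of \eqref{poho} is at most
$C(a_n+b_n)$ in absolute value. By Lemmas \ref{slab} and \ref{agmon}, this is at
most $CM^3e^{-d(n)}$. On the right side,
$$(X(x)-X(y))\cdot(x-y)=\big(\eta(x_1-n)-\eta(y_1-n)\big)(x_1-y_1)$$
is nonnegative everywhere, and it is at least $1$ when $x_1\ge n+1$ and $y_1\le n$.
As $\kappa\ne0$, \eqref{force1} follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th2}}]
We may assume $u\neq0$. Carry out the construction of Section \ref{s2} in each
coordinate direction. This gives finite nonempty sets
$\cB^{(1)},\dots,\cB^{(N)}\subset\Z$. Let $L$ be the largest of their diameters.
After permuting the coordinates and translating by a vector of $\Z^N$, we have
$$\cB^{(i)}\subset[0,L]\ \text{ for all }i,\qquad 0,L\in\cB^{(1)}=\cB.$$
Write $|x|_\infty=\max_i|x_i|$. Lemma \ref{agmon}, applied in each direction, gives
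\begin{equation}\label{tail}
\int_{|x|_\infty>L+r}\big(|\nabla u|^2+|u|^2\big)\le CM^2e^{-r},\qquad r\ge0.
\end{equation}
We shall prove that $L\le C\varrho(M)$.

\medskip
\noindent\textbf{Step 1:} The gaps of $\cB$ have at most logarithmic length.

The set $\{|x|_\infty>L+r\}$ is a union of $2N$ half-spaces. By \eqref{tail} and the
Sobolev inequality on each of them, there is $C_2$ such that the cube
$\mathcal Q=\{|x|_\infty\le L+C_2\log M\}$ satisfies
$$\int_{\R^N\setminus\mathcal Q}|u|^p\le\frac12M^{-K}.$$
Apply Lemma \ref{heavy} to $0\in\cB$ and to $L\in\cB$. We get integers $m_-\le R$
and $m_+\ge L-R$ with
$$\int_{\Sigma_{m_\pm}\cap\mathcal Q}|u|^p\ge\frac12M^{-K}.$$
Let $n$ be an integer with $R<n<L-R$. Then $\Sigma_{m_-}\subset\{y_1\le n\}$ and
$\Sigma_{m_+}\subset\{x_1\ge n+1\}$. So \eqref{force1} implies
$$\frac{cM^{-2K}}{(L+C_2\log M)^{\lambda+2}}\le CM^3e^{-d(n)}.$$
Hence there is a positive integer $\ell\le C\log(M+L)$ such that
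\begin{equation}\label{gap}
d(n)\le\ell\qquad\text{for all integers }n\text{ with }R<n<L-R.
\end{equation}

\noindent\textbf{Step 2:} The bound on $L$.

Define $k(j)=\big(1+(|j|-\ell)_+\big)^{-\lambda}$ for $|j|\le R+\ell$, and $k(j)=0$
otherwise. Let $R<n<L-R$. By \eqref{gap} there is $n'\in\cB$ with $|n-n'|\le\ell$.
If $|m-n'|\le R$, then $(1+|n'-m|)^{-\lambda}\le k(n-m)$. Therefore \eqref{near},
applied to $n'$, gives
$$\frac{\epsilon_0}2\le\sum_mw_mk(n-m).$$
We sum over these $n$ and use \eqref{slab1}:
$$L-2R-1\le CM\sum_jk(j)\le CM\Big(\ell+\sum_{j=1}^{R+1}j^{-\lambda}\Big).$$
This also holds if there is no such $n$. The last sum is at most
$CM^{1/\lambda-1}$ if $\lambda<1$, and at most $C\log M$ if $\lambda\ge1$. Thus
$$L\le C\varrho(M)+CM\log\Big(1+\frac LM\Big).$$
The last term is at most $L/2+C'M$, so $L\le C\varrho(M)$. Since
$|x|\le\sqrt N|x|_\infty$, \eqref{loc} now follows from \eqref{tail}. The factor
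$CM^2$ is absorbed by adding $C\log M$ to the radius.

\medskip
\noindent\textbf{Step 3:} Compactness.

Let $u_j$ be solutions with $S(u_j)$ bounded. By \eqref{nehari} they are bounded in
$H$. Translate them so that $x_{u_j}=0$. By \eqref{loc} and Rellich's theorem, a
subsequence converges in $L^2$ to some $u\in H$. By interpolation $[u_j-u]\to0$.
Then \eqref{lip} shows that $u_j=(1-\Delta)^{-1}\cN(u_j)$ converges in $H$.
\end{proof}

\section{Discreteness of the spectrum}\label{s4}

From now on $p=2$.

\begin{Lem}\label{LS}
Let $Q$ solve \eqref{eq}. There are $\theta\in(0,1]$ and $C>0$ such that
\begin{equation}\label{LS1}
|S(v)-S(Q)|\le C\|S'(v)\|_*^{1+\theta}
\end{equation}
for all $v$ in a neighbourhood of $Q$ in $H$. Moreover, the set of solutions is
locally connected at $Q$.
\end{Lem}

\begin{proof}
The functional $S$ is a continuous polynomial of degree four on the real Hilbert
space $H$, so it is analytic. We have $S''(Q)=1-\Delta-\cN'(Q)$, where
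$$\cN'(Q)v=\big(\kappa\Phi_Q+g|Q|^2\big)v
+2\Big(\kappa|x|^{-\lambda}*\operatorname{Re}(\bar Qv)
+g\operatorname{Re}(\bar Qv)\Big)Q.$$
Let $v_j\rightharpoonup0$ in $H$. Then $v_j$ is bounded in $L^{q_i}$ and tends to
zero in $L^{q_i}_{\rm loc}$, for $i=1,2$. Since $\Phi_Q\in L^{2N/\lambda}$ and
$Q\in L^{q_i}$, it follows that $\Phi_Qv_j\to0$ in $L^{q_1'}$ and $\bar Qv_j\to0$
in $L^{q_i/2}$. By \eqref{HLS} and H\"older's inequality, $\cN'(Q)v_j\to0$ in
$H^{-1}$. So $\cN'(Q)$ is compact and $S''(Q)$ is Fredholm of index zero. Now apply
Lemma \ref{simon}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th3}}]
Suppose that $u_j$ are solutions with $S(u_j)\le\Lambda$ which have pairwise
distinct levels, or lie in pairwise distinct components. A translation changes
neither the level nor the component. So by Theorem \ref{th2} we may assume that
$u_j\to Q$ in $H$, where $Q$ is a solution. By Lemma \ref{LS}, for large $j$ we have
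$S(u_j)=S(Q)$ and $u_j$ lies in the component of $Q$. This is a contradiction.
\end{proof}

In the rest of this section we consider the Schr\"odinger--Newton case. Let
$0\ne u\in H$ satisfy $-\Delta u+\omega u=\Phi_uu$ for some $\omega\in\R$. Testing
with $u$, and using \eqref{poho} with $X(x)=x$, we find
$$|\nabla u|_2^2+\omega|u|_2^2=\int\Phi_u|u|^2,\qquad
\frac12|\nabla u|_2^2+\frac32\omega|u|_2^2=\frac54\int\Phi_u|u|^2.$$
Therefore
\begin{equation}\label{virial}
\omega|u|_2^2=3|\nabla u|_2^2>0,\qquad\text{and}\qquad
|u|_2^2=3S(u)\ \text{ if }\omega=1.
\end{equation}

The following vortex solutions give infinitely many levels and prove Remark
\ref{rem-sharp}. Their existence is obtained by a standard equivariant argument,
compare \cite{CCS}.

\begin{Prop}\label{vortex}
In the Schr\"odinger--Newton case, \eqref{eq} has solutions $u_n$, $n\ge1$, with
$$0<S(u_1)<S(u_2)<\cdots,\qquad S(u_n)\le\frac{Cn}{\log n}\quad(n\ge2).$$
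The numbers $M_n=2+\|u_n\|^2$ tend to infinity. There is $c>0$ such that no ball of
radius $cM_n\log M_n$ contains more than one third of $\int|u_n|^2$.
\end{Prop}

\begin{proof}
In cylindrical coordinates $(r,\phi,z)$, let $H_n$ be the closed subspace of $H$
formed by the functions $f(r,z)e^{in\phi}$. Put
$$D(v)=\int\Phi_v|v|^2,\qquad \beta_n=\sup\{D(v):v\in H_n,\ \|v\|=1\}.$$
Let $v_j$ be a maximizing sequence. By Lemma \ref{lions}, along a subsequence there
are points $y_j$ with $\int_{B_1(y_j)}|v_j|^2\ge c>0$. Since $|v_j|$ is axially
symmetric and bounded in $L^2$, the points $y_j$ stay at a bounded distance from the
axis. After translations along the axis, we may thus assume that
$v_j\rightharpoonup v\ne0$.

Now $|v_j|^2-|v_j-v|^2\to|v|^2$ strongly and $|v_j-v|^2\rightharpoonup0$ weakly in
$L^{6/5}$. Hence $D(v_j)=D(v)+D(v_j-v)+o(1)$. With $t=\|v\|^2\in(0,1]$, this gives
$\beta_n\le\beta_n(t^2+(1-t)^2)$. So $t=1$ and $v$ is a maximizer. The map
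$(1-\Delta)^{-1}\cN$ preserves $H_n$. Therefore $u_n=\beta_n^{-1/2}v$ solves
\eqref{eq}, and $S(u_n)=1/(4\beta_n)$.

For $v=fe^{in\phi}$ we have
\begin{equation}\label{cyl}
|\nabla v|^2=|\nabla f|^2+n^2r^{-2}|f|^2.
\end{equation}
Multiplying a maximizer in $H_{n+1}$ by $e^{-i\phi}$ gives an element of $H_n$ with
the same value of $D$ and a strictly smaller norm. So $\beta_{n+1}<\beta_n$.

For $n\ge2$ take $v=\chi(r-n,z)e^{in\phi}$, where $\chi\ne0$ is a fixed smooth
function supported in the disc of radius $1/2$. Then $\|v\|^2\le Cn$. Two points of
the support whose angles differ by $s\in[1/n,\pi]$ are at distance at most $Cns$.
Hence
$$D(v)\ge cn^2\int_{1/n}^\pi\frac{ds}{ns}\ge cn\log n.$$
Thus $\beta_n\ge c\log n/n$. This proves the bound on $S(u_n)$, and it implies
$M_n\log M_n\le Cn$. By Theorem \ref{th3}, $M_n\to\infty$.

Finally, let $B$ be a ball of radius $n/10$. If $B\subset\{r\le n\}$, then
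\eqref{cyl} and \eqref{virial} give
$\int_B|u_n|^2\le|\nabla u_n|_2^2=\frac13|u_n|_2^2$. Otherwise $B$ and its rotations
about the axis by $\pm2\pi/3$ are disjoint, and the same bound follows by symmetry.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th1}}]
By \eqref{virial}, every eigenvalue $\mu$ is negative. Write
$u(x)=|\mu|v(\sqrt{|\mu|}\,x)$. Then $u$ solves \eqref{SN} if and only if $v$ solves
\eqref{eq} and $|\mu|^{1/2}|v|_2^2=1$. By \eqref{virial}, the last condition reads
$$\mu=-\frac1{9S(v)^2}.$$
By Theorem \ref{th3} and Proposition \ref{vortex}, the nonzero critical values of
$S$ form a sequence $0<c_1<c_2<\cdots\to\infty$, with
$c_n\le S(u_n)\le Cn/\log n$ for $n\ge2$. So the eigenvalues are exactly the numbers
$\mu_n=-1/(9c_n^2)$. The remaining assertions follow from Theorems \ref{th2} and
\ref{th3}.
\end{proof}

\section{A one-sided gradient inequality}\label{s5}

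Inequality \eqref{LS1} holds only near one solution. The next inequality holds on a
whole sublevel set, including the part where compactness fails.

\begin{Prop}\label{oneside}
Assume $(H)$, $p=2$ and $\kappa>0$. For every $c_*\in\R$ there are $\delta>0$ and
$\theta\in(0,1)$ such that
$$S(u)-c_*\le\|S'(u)\|_*^{1+\theta}\qquad
\text{for all }u\in H\text{ with }S(u)\le c_*+\delta.$$
\end{Prop}

\begin{proof}
Otherwise there are $u_n\in H$ such that, with $\epsilon_n=\|S'(u_n)\|_*$,
\begin{equation}\label{contra}
\epsilon_n^{1+1/n}<S(u_n)-c_*\le\frac1n.
\end{equation}
Then $\epsilon_n\to0$ and $S(u_n)\to c_*$. By Lemma \ref{split}, along a subsequence,
\begin{equation}\label{decomp}
u_n=\sum_{j=1}^kQ_j(\cdot-x_{n,j})+r_n,\qquad \|r_n\|\to0,\qquad
c_*=\sum_{j=1}^kS(Q_j).
\end{equation}
It suffices to find $C,\theta>0$, independent of $n$, such that
\begin{equation}\label{goal}
S(u_n)-c_*\le C\epsilon_n^{1+\theta}\qquad\text{for large }n,
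\end{equation}
since this contradicts \eqref{contra}. If $k=0$ or $k=1$, then \eqref{goal} is
\eqref{LS1} at $0$ or at $Q_1$. So let $k\ge2$, and put
$$d_n=\min_{i\ne j}|x_{n,i}-x_{n,j}|\to\infty,\qquad
\sigma_n=\epsilon_n+d_n^{-\lambda}.$$
Below $n$ is large and the constants do not depend on $n$.

\medskip
\noindent\textbf{Step 1:} The estimate away from the peaks.

Let $\rho(x)=\min_j|x-x_{n,j}|$ and
$\tau(r)=\int_{\rho>r}(|\nabla u_n|^2+|u_n|^2)$. By \eqref{decomp},
$$\Phi_{u_n}\le(k+1)\Big(\sum_j\Phi_{Q_j}(\cdot-x_{n,j})+\Phi_{r_n}\Big).$$
So the $L^{2N/\lambda}$ norm of $\Phi_{u_n}$ on $\{\rho>r_0\}$ is as small as we
wish if $r_0$ and $n$ are large. The same is true of $[u_n]_{\{\rho>r_0\}}$. By the
H\"older and Sobolev inequalities, we can fix $r_0$ so that
$$\int\big(\kappa\Phi_{u_n}+|g||u_n|^2\big)|v|^2\le\frac14\|v\|^2
\qquad\text{if }v\in H\text{ vanishes on }\{\rho\le r_0\}.$$
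For $r\ge r_0$ let $\zeta=\min\{(\rho-r)_+,1\}$. Then
$\|\zeta^2u_n\|\le2\|\zeta u_n\|$, and
\begin{align*}
\|\zeta u_n\|^2&=\langle S'(u_n),\zeta^2u_n\rangle+\int|\nabla\zeta|^2|u_n|^2
+\int\big(\kappa\Phi_{u_n}+g|u_n|^2\big)|\zeta u_n|^2\\
&\le4\epsilon_n^2+\tau(r)-\tau(r+1)+\frac12\|\zeta u_n\|^2.
\end{align*}
Since $\tau(r+1)\le\|\zeta u_n\|^2$, we get
$\tau(r+1)\le\frac23\tau(r)+\frac83\epsilon_n^2$. By iteration,
\begin{equation}\label{out}
\tau(d_n/6)\le C\epsilon_n^2+C(2/3)^{d_n/6}\le C\sigma_n^2.
\end{equation}

\noindent\textbf{Step 2:} Separating the peaks.

Fix $\chi\in C_c^\infty(B_{1/3})$ with $\chi=1$ on $B_{1/6}$. Set
$$v_j=\chi\Big(\frac{\cdot-x_{n,j}}{d_n}\Big)u_n,\qquad v=\sum_jv_j.$$
The supports of the $v_j$ are at mutual distance at least $d_n/3$, and
$v_j(\cdot+x_{n,j})\to Q_j$ in $H$. By \eqref{out}, $\|u_n-v\|\le C\sigma_n$. As
$S''$ is bounded on bounded sets, Taylor's formula at $u_n$ gives
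\begin{equation}\label{cut}
|S(u_n)-S(v)|\le C\sigma_n^2,\qquad \|S'(v)\|_*\le C\sigma_n.
\end{equation}
Since the supports are disjoint,
\begin{equation}\label{sum}
S(v)=\sum_jS(v_j)-\frac\kappa2\sum_{i<j}\int\Phi_{v_i}|v_j|^2,\qquad
S'(v)=\sum_jS'(v_j)-\kappa\sum_{i\ne j}\Phi_{v_i}v_j.
\end{equation}
For $i\ne j$ we have $\Phi_{v_i}\le Cd_n^{-\lambda}$ on the support of $v_j$. Hence
$\|\sum_jS'(v_j)\|_*\le C\sigma_n$. The distribution $S'(v_j)$ is supported in the
support of $v_j$. Multiplying the sum by a cutoff with bounded gradient, we obtain
$\|S'(v_j)\|_*\le C\sigma_n$ for each $j$. Now apply \eqref{LS1} at
$Q_1,\dots,Q_k$, and let $\theta$ be the smallest of the exponents. This gives
\begin{equation}\label{pieces}
\sum_jS(v_j)\le c_*+C\sigma_n^{1+\theta}.
\end{equation}

\noindent\textbf{Step 3:} The attraction absorbs the errors.

All the integrals $\int\Phi_{v_i}|v_j|^2$ are nonnegative. For a pair with
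$|x_{n,i}-x_{n,j}|=d_n$ we have
$$\int\Phi_{v_i}|v_j|^2\ge(2d_n)^{-\lambda}|v_i|_2^2|v_j|_2^2\ge cd_n^{-\lambda},$$
because $Q_i,Q_j\ne0$. Since $\kappa>0$, \eqref{cut}--\eqref{pieces} yield
$$S(u_n)-c_*\le C\epsilon_n^{1+\theta}+Cd_n^{-\lambda(1+\theta)}-cd_n^{-\lambda}.$$
For large $n$ the last two terms have a negative sum. This proves \eqref{goal}.
\end{proof}

\section{The non-existence of multi-solitons}\label{s6}

In this section the assumptions of Theorem \ref{th4} hold. Define $s$ by
$\frac1s=\frac12-\frac\lambda{3N}$. Then $H\subset L^s$, since $\lambda\le3$. By
\eqref{HLS} and H\"older's inequality,
$$\big|\big(|x|^{-\lambda}*(v_1v_2)\big)v_3\big|_2\le C|v_1|_s|v_2|_s|v_3|_s.$$
If $g\ne0$, then $N\le3$ and $H\subset L^6$. So $\cN$ is a continuous cubic
polynomial from $H$ to $L^2$. The usual contraction argument gives a unique maximal
solution of \eqref{KG}, which belongs to
$C([0,T);H)\cap C^1([0,T);L^2)\cap C^2([0,T);H^{-1})$ and blows up in $H\times L^2$
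if $T<\infty$. Its energy satisfies
\begin{equation}\label{energy}
E(t):=\frac12|u_t|_2^2+S(u),\qquad E'(t)=-2\gamma|u_t|_2^2.
\end{equation}
Assume that $T=\infty$. Constants may now depend on $u$.

\begin{Lem}\label{bounded}
The function $G(t)=|u_t|_2^2+\|u\|^2$ is bounded on $[0,\infty)$.
\end{Lem}

\begin{proof}
Let $y=\frac12|u|_2^2$. Testing \eqref{KG} with $u$, we get
\begin{equation}\label{ode}
y''+2\gamma y'=3|u_t|_2^2+\|u\|^2-4E(t).
\end{equation}
Suppose that $y$ is unbounded. Choose $t_0$ with $y(t_0)>2E(0)$ and $y'(t_0)>0$. As
long as $y'>0$ after $t_0$, the right side of \eqref{ode} is at least $2y-4E(0)>0$,
so $e^{2\gamma t}y'$ increases. Hence $y'>0$ on $[t_0,\infty)$ and $y\to\infty$. Put
$$Y=y+2\gamma\int_{t_0}^ty,\qquad Z=|u_t|_2^2+2\gamma\int_{t_0}^t|u_t|_2^2.$$
By \eqref{energy} and \eqref{ode}, $Y''\ge3Z$. By the Cauchy--Schwarz inequality,
$$\big(Y'-2\gamma y(t_0)\big)^2
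=\Big(\langle u,u_t\rangle+2\gamma\int_{t_0}^t\langle u,u_t\rangle\Big)^2\le2YZ.$$
Since $Y'\ge2\gamma y\to\infty$, it follows that $YY''\ge\frac54(Y')^2$ for large
$t$. Then $Y^{-1/4}$ is positive, strictly decreasing and concave on a half-line,
which is impossible. So $y$ is bounded.

By \eqref{ode}, $G\le y''+2\gamma y'+4E(0)$. We multiply by translates of a fixed
nonnegative test function and integrate by parts. This gives $\int_{t-1}^tG\le C$
for $t\ge2$. In particular, $G(t')\le C$ for some $t'\in[t-1,t]$. Also
$G'\le2|u_t|_2|\cN(u)|_2\le CG^2$. By Gronwall's inequality,
$G(t)\le G(t')\exp\big(C\int_{t'}^tG\big)\le C$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th4}}]
By \eqref{energy} and Lemma \ref{bounded}, $E(t)$ decreases to a finite limit $c_*$.
Put
$$z=(1-\Delta)^{-1}S'(u)=u-(1-\Delta)^{-1}\cN(u),\qquad W=|u_t|_2+\|z\|.$$
Then $\|z\|=\|S'(u)\|_*$, and $W$ is bounded.

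\medskip
\noindent\textbf{Step 1:} A strict Lyapunov function.

The operator $\cN'(u):H\to L^2$ is bounded and symmetric, and it depends
continuously on $u\in H$. By duality it extends to an operator from $L^2$ to
$H^{-1}$ with the same properties. Hence $z\in C([0,\infty);H)\cap
C^1([0,\infty);L^2)$ and $|z_t|_2\le C|u_t|_2$. Since $u_{tt}=-2\gamma u_t-S'(u)$,
$$\frac d{dt}\langle u_t,z\rangle
=\langle u_t,z_t\rangle-2\gamma\langle u_t,z\rangle-\|z\|^2
\le C|u_t|_2^2-\frac12\|z\|^2.$$
So for a small fixed $\epsilon>0$, the function
$F=E-c_*+\epsilon\langle u_t,z\rangle$ satisfies
\begin{equation}\label{lyap}
F'\le-cW^2.
\end{equation}
As $F$ is bounded, there are $t_j\to\infty$ with $W(t_j)\to0$. Then $F(t_j)\to0$, so
$F$ decreases to $0$. If $F$ vanishes at some time, then $W=0$ from that time on and
the theorem holds. So assume that $F>0$.

\medskip
\noindent\textbf{Step 2:} Convergence in $L^2$.

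For large $t$ we have $S(u)\le E(t)\le c_*+\delta$. Proposition \ref{oneside} gives
$$F\le\frac12|u_t|_2^2+\|z\|^{1+\theta}+\epsilon|u_t|_2\|z\|\le CW^{1+\theta}.$$
Only an upper bound for $S(u)-c_*$ is needed here. Together with \eqref{lyap}, this
yields
$$F'\le-cF^{\frac2{1+\theta}},\qquad -\big(F^{\frac\theta{1+\theta}}\big)'\ge cW.$$
Therefore, for large $t$,
$$F(t)\le Ct^{-\frac{1+\theta}{1-\theta}},\qquad
\int_t^\infty|u_t|_2\le Ct^{-\frac\theta{1-\theta}}.$$
So $u(t)$ converges in $L^2$ to a function $Q$, and $Q\in H$ by Lemma \ref{bounded}.
By interpolation, $[u(t)-Q]\le Ct^{-\beta'}$ for some $\beta'>0$.

\medskip
\noindent\textbf{Step 3:} Convergence in the energy space.

By \eqref{lip}, $u(t_j)=z(t_j)+(1-\Delta)^{-1}\cN(u(t_j))$ converges in $H$ to
$(1-\Delta)^{-1}\cN(Q)$. Hence $Q$ solves \eqref{eq} and $S(Q)=c_*$. Since
$S'(Q)=0$, \eqref{lip} also gives
$$S(u)-S(Q)=\frac12\|u-Q\|^2+O\big([u-Q]^2\big).$$
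By \eqref{energy} and \eqref{lyap},
$E(t)-c_*=2\gamma\int_t^\infty|u_t|_2^2\le CF(t)$. We conclude that
$$|u_t|_2^2+\|u-Q\|^2\le CF(t)+C[u-Q]^2.$$
The right side decays like a negative power of $t$, and the proof is complete.
\end{proof}

\appendix

\section{Some known results}\label{sa}

The Hardy--Littlewood--Sobolev inequality \cite[Theorem 4.3]{LL} states that
\begin{equation}\label{HLS}
\big||x|^{-\lambda}*f\big|_t\le C|f|_r\qquad\text{if }1<r,t<\infty,\quad
\frac1r+\frac\lambda N=1+\frac1t.
\end{equation}
In particular, $|\Phi_u|_{2N/\lambda}\le C|u|_{q_1}^p$. Since $p\ge2$, \eqref{HLS}
and H\"older's inequality give
\begin{equation}\label{lip}
|\langle\cN(u)-\cN(v),\varphi\rangle|\le C\big([u]+[v]\big)^{2p-2}[u-v][\varphi].
\end{equation}
Testing \eqref{eq} with $u$, we see that every nonzero solution satisfies
\begin{equation}\label{nehari}
S(u)=\frac{p-1}{2p}\|u\|^2,\qquad\|u\|\ge c_0>0.
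\end{equation}
By \eqref{HLS} and Rellich's theorem, $\cN:H\to H^{-1}$ is weakly sequentially
continuous.

\begin{Lem}[{\cite[Lemma I.1]{Lions84}}]\label{lions}
If $v_j$ is bounded in $H$ and $\sup_y\int_{B_1(y)}|v_j|^2\to0$, then $v_j\to0$ in
$L^s$ for all $s\in(2,2^*)$.
\end{Lem}

\begin{Lem}[\cite{Simon,FM,BM}]\label{simon}
Let $\mathcal E$ be a real analytic function on a real Hilbert space $X$. Let $Q$ be
a critical point at which $\mathcal E''(Q):X\to X^*$ is Fredholm of index zero. Then
there are $\theta\in(0,1]$ and $C>0$ such that
$|\mathcal E(v)-\mathcal E(Q)|\le C\|\mathcal E'(v)\|_{X^*}^{1+\theta}$ near $Q$.
Moreover, the critical set of $\mathcal E$ is locally connected at $Q$.
\end{Lem}

The inequality is that of \L ojasiewicz and Simon, in the form given in \cite{FM}.
For the last assertion, the analytic Lyapunov--Schmidt reduction identifies the
critical set near $Q$ with a real analytic subset of a neighbourhood of $0$ in
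$\ker\mathcal E''(Q)$. Such sets are locally connected \cite{BM}.

The following splitting lemma is standard. We recall the proof in our setting.

\begin{Lem}\label{split}
Let $p=2$, $S(u_n)\to c_*$ and $\|S'(u_n)\|_*\to0$. Along a subsequence,
\eqref{decomp} holds for some $k\ge0$, nonzero solutions $Q_1,\dots,Q_k$ of
\eqref{eq}, and points with $|x_{n,i}-x_{n,j}|\to\infty$ for $i\ne j$.
\end{Lem}

\begin{proof}
The identity $\|u_n\|^2=4S(u_n)-\langle S'(u_n),u_n\rangle$ shows that $u_n$ is
bounded and $\|u_n\|^2\to4c_*$. Suppose that $k\ge0$ profiles have been found, with
$r_n(\cdot+x_{n,j})\rightharpoonup0$ for $j\le k$. Then
\begin{equation}\label{orth}
\|u_n\|^2=\sum_{j\le k}\|Q_j\|^2+\|r_n\|^2+o(1).
\end{equation}
If $[r_n]\not\to0$, Lemma \ref{lions} gives a subsequence and points $x_{n,k+1}$
with $r_n(\cdot+x_{n,k+1})\rightharpoonup Q_{k+1}\ne0$. These points diverge from
the previous ones. So $Q_{k+1}$ is the weak limit of $u_n(\cdot+x_{n,k+1})$, and it
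solves \eqref{eq}. By \eqref{nehari} and \eqref{orth}, the process stops. At that
stage $[r_n]\to0$, and \eqref{lip} gives
$$\|r_n\|^2=\langle S'(u_n),r_n\rangle+\langle\cN(u_n),r_n\rangle+o(1)\to0.$$
Finally, $c_*=\sum_jS(Q_j)$ by \eqref{nehari} and \eqref{orth}.
\end{proof}

\section{Regularity and a Pohozaev identity}\label{sb}

The identity below is a version, for general vector fields, of the local Pohozaev
identity used in \cite{GLWY,LPW}.

\begin{Prop}
Assume $(H)$. Let $\omega\in\R$, and let $u\in H$ solve
$-\Delta u+\omega u=\cN(u)$. Let $X$ be a smooth vector field which is bounded
together with its derivatives, or let $X(x)=x$. Then
\begin{equation}\label{poho}
\begin{split}
&\operatorname{Re}\int\sum_{i,j}\partial_iX_j\,\partial_iu\,\partial_j\bar u
-\int\operatorname{div}X\Big(\frac12|\nabla u|^2+\frac\omega2|u|^2
-\frac\kappa p\Phi_u|u|^p-\frac g{2p}|u|^{2p}\Big)\\
&\qquad=\frac{\kappa\lambda}{2p}\iint
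\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^{\lambda+2}}|u(x)|^p|u(y)|^p\,dx\,dy.
\end{split}
\end{equation}
\end{Prop}

\begin{proof}
We first show that $u\in H^2$. Let $v=u(\cdot+h)-u$. The equation is translation
invariant, so \eqref{lip} and interpolation give
$$\|v\|^2\le C|v|_2^2+C[v]^2\le\frac12\|v\|^2+C|v|_2^2\le\frac12\|v\|^2+C|h|^2,$$
with $C$ depending on $u$ but not on $h$. Hence $u\in H^2$.

Let $X$ be bounded with bounded derivatives. For small $t$, the map
$T_t(x)=x+tX(x)$ is a diffeomorphism. Since $u\in H^2$, the curve
$u^t=u\circ T_t^{-1}$ is differentiable in $H$ at $t=0$. So the derivative of
$S(u^t)+\frac{\omega-1}2|u^t|_2^2$ vanishes at $t=0$. We compute it after the change
of variables $T_t$. The nonlocal integral becomes
$$\iint\frac{|u(x)|^p|u(y)|^p}{|T_t(x)-T_t(y)|^\lambda}
\det DT_t(x)\det DT_t(y)\,dx\,dy.$$
As $X$ is Lipschitz, we may differentiate under the integral sign. The derivative
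at $t=0$ is $2\int(\operatorname{div}X)\Phi_u|u|^p$ minus $\lambda$ times the double
integral in \eqref{poho}. The derivative of $\frac12|\nabla u^t|_2^2$ is
$$\frac12\int(\operatorname{div}X)|\nabla u|^2
-\operatorname{Re}\int\sum_{i,j}\partial_iX_j\,\partial_iu\,\partial_j\bar u.$$
In the two remaining local terms, the integrand is multiplied by
$\operatorname{div}X$. Adding up, we obtain \eqref{poho}.

For $X(x)=x$, apply \eqref{poho} to $x\chi(x/r)$, where $\chi\in C_c^\infty$ equals
$1$ near $0$. These fields are uniformly Lipschitz, so we can let $r\to\infty$ by
dominated convergence.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ashida} S. Ashida, {\em Finiteness of the number of critical values of the
Hartree--Fock energy functional less than a constant smaller than the first energy
threshold,} Kyushu J. Math. {\bf 75} (2021).

\bibitem{BM} E. Bierstone, P. Milman, {\em Semianalytic and subanalytic sets,} Publ.
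Math. Inst. Hautes \'Etudes Sci. {\bf 67} (1988), 5--42.

\bibitem{BRS} N. Burq, G. Raugel, W. Schlag, {\em Long time dynamics for damped
Klein--Gordon equations,} Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 50} (2017), 1447--1498.

\bibitem{Cazenave} T. Cazenave, {\em Uniform estimates for solutions of nonlinear
Klein--Gordon equations,} J. Funct. Anal. {\bf 60} (1985), 36--55.

\bibitem{CCS} S. Cingolani, M. Clapp, S. Secchi, {\em Multiple solutions to a
magnetic nonlinear Choquard equation,} Z. Angew. Math. Phys. {\bf 63} (2012),
233--248.

\bibitem{CMY} R. C\^ote, Y. Martel, X. Yuan, {\em Long-time asymptotics of the
one-dimensional damped nonlinear Klein--Gordon equation,} Arch. Ration. Mech. Anal.
{\bf 239} (2021), 1837--1874.

\bibitem{CMYZ} R. C\^ote, Y. Martel, X. Yuan, L. Zhao, {\em Description and
classification of 2-solitary waves for nonlinear damped Klein--Gordon equations,}
Comm. Math. Phys. {\bf 388} (2021), 1557--1601.

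\bibitem{FLZ} S. Fan, G.-D. Li, J. Zhang, {\em Symmetry, uniqueness and
nondegeneracy of positive solutions of the Choquard equation,} arXiv:2611.02980.

\bibitem{FM} P. Feehan, M. Maridakis, {\em \L ojasiewicz--Simon gradient
inequalities for analytic and Morse--Bott functions on Banach spaces,} J. Reine
Angew. Math. {\bf 765} (2020), 35--67.

\bibitem{Feireisl} E. Feireisl, {\em Finite energy travelling waves for nonlinear
damped wave equations,} Quart. Appl. Math. {\bf 56} (1998), 55--70.

\bibitem{FNSS} S. Fu\v c\'ik, J. Ne\v cas, J. Sou\v cek, V. Sou\v cek, {\em Spectral
Analysis of Nonlinear Operators,} Lecture Notes in Math. 346, Springer, 1973.

\bibitem{GVS} M. Ghimenti, J. Van Schaftingen, {\em Nodal solutions for the Choquard
equation,} J. Funct. Anal. {\bf 271} (2016), 107--135.

\bibitem{GLWY} Q. Guo, P. Luo, C. Wang, J. Yang, {\em Existence and local uniqueness
of normalized peak solutions for a Schr\"odinger--Newton system,} arXiv preprint,
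August 2020.

\bibitem{HJ} A. Haraux, M. A. Jendoubi, {\em Convergence of bounded weak solutions of
the wave equation with dissipation and analytic nonlinearity,} Calc. Var. Partial
Differential Equations {\bf 9} (1999), 95--124.

\bibitem{HMT} R. Harrison, I. Moroz, K. P. Tod, {\em A numerical study of the
Schr\"odinger--Newton equations,} Nonlinearity {\bf 16} (2003), 101--122.

\bibitem{Lenzmann} E. Lenzmann, {\em Uniqueness of ground states for
pseudorelativistic Hartree equations,} Anal. PDE {\bf 2} (2009), 1--27.

\bibitem{Levine} H. A. Levine, {\em Some additional remarks on the nonexistence of
global solutions to nonlinear wave equations,} SIAM J. Math. Anal. {\bf 5} (1974),
138--146.

\bibitem{Lieb} E. H. Lieb, {\em Existence and uniqueness of the minimizing solution
of Choquard's nonlinear equation,} Studies in Appl. Math. {\bf 57} (1976/77),
93--105.

\bibitem{LL} E. H. Lieb, M. Loss, {\em Analysis,} second ed., Amer. Math. Soc.,
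Providence, RI, 2001.

\bibitem{Lions80} P.-L. Lions, {\em The Choquard equation and related questions,}
Nonlinear Anal. {\bf 4} (1980), 1063--1072.

\bibitem{Lions84} P.-L. Lions, {\em The concentration-compactness principle in the
calculus of variations. The locally compact case II,} Ann. Inst. H. Poincar\'e Anal.
Non Lin\'eaire {\bf 1} (1984), 223--283.

\bibitem{LPW} P. Luo, S. Peng, C. Wang, {\em Uniqueness of positive solutions with
concentration for the Schr\"odinger--Newton problem,} Calc. Var. Partial
Differential Equations {\bf 59} (2020), Paper No. 60.

\bibitem{MPT} I. M. Moroz, R. Penrose, P. Tod, {\em Spherically-symmetric solutions
of the Schr\"odinger--Newton equations,} Classical Quantum Gravity {\bf 15} (1998),
2733--2742.

\bibitem{MVS} V. Moroz, J. Van Schaftingen, {\em Groundstates of nonlinear Choquard
equations: existence, qualitative properties and decay asymptotics,} J. Funct. Anal.
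{\bf 265} (2013), 153--184.

\bibitem{Guide} V. Moroz, J. Van Schaftingen, {\em A guide to the Choquard equation,}
J. Fixed Point Theory Appl. {\bf 19} (2017), 773--813.

\bibitem{SSYY} L. Shan, W. Shuai, P. Yang, J. Ye, {\em Existence of solution for
Schr\"odinger--Newton system with vanishing magnetic potential,} arXiv:2610.17945.

\bibitem{Simon} L. Simon, {\em Asymptotics for a class of nonlinear evolution
equations, with applications to geometric problems,} Ann. of Math. {\bf 118} (1983),
525--571.

\bibitem{TM} P. Tod, I. M. Moroz, {\em An analytical approach to the
Schr\"odinger--Newton equations,} Nonlinearity {\bf 12} (1999), 201--216.

\bibitem{WW} J. Wei, M. Winter, {\em Strongly interacting bumps for the
Schr\"odinger--Newton equations,} J. Math. Phys. {\bf 50} (2009), 012905.

\bibitem{XZZ} J. Xia, C. Zhang, X. Zhang, {\em Positive solutions to the nonlinear
Choquard equation: symmetry, uniqueness, and nondegeneracy,} arXiv:2611.05138.

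\end{thebibliography}
\end{document}
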